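\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BP}{\mathbf{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\Hom}{\operatorname{\mathsf{Hom}}}
\newcommand{\Ext}{\operatorname{\mathsf{Ext}}}
\newcommand{\RHom}{\operatorname{\mathsf{RHom}}}
\newcommand{\CHom}{\mathcal{H}\mathit{om}}
\newcommand{\CExt}{\mathcal{E}\mathit{xt}}
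\newcommand{\RCHom}{\mathsf{R}\mathcal{H}\mathit{om}}
\newcommand{\RG}{\mathsf{R}\Gamma}
\newcommand{\Perf}{\operatorname{\mathsf{Perf}}}
\newcommand{\Spec}{\operatorname{\mathsf{Spec}}}
\newcommand{\trd}{\operatorname{\mathsf{trd}}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\OGr}{\mathsf{OGr}}
\newcommand{\Fl}{\mathsf{Fl}}
\newcommand{\van}{\mathsf{van}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Adjoint varieties and homological projective duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a criterion for the homological projective dual of a Fano variety
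to be a noncommutative variety finite over the dual projective space,
and a topological obstruction to this.
As an application we show that the adjoint variety of a simple Lie algebra
has such a dual if and only if the algebra is not of type $D$ or $E$.
The dual is a twisted noncommutative crepant resolution of a spectral covering.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section*{Introduction}

Homological projective duality describes the derived categories of all linear
sections of a variety $X\subset\PP(V)$ by means of one category $\CC$, linear
over $\PP(V^*)$. This category exists for formal reasons \cite{K2,P}, and the
description becomes useful when $\CC$ is recognized as a geometric object.
The model case is that of quadrics, where $\CC$ is the derived category of
modules over the even part of the universal Clifford algebra \cite{K3}.
Already in \cite{K1}, where the duality was introduced, Kuznetsov asked whether
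$\CC$ can be proved to be geometric. He treated varieties whose derived category
is generated by the twists of an exceptional pair. For these he constructed a
candidate for the dual as a moduli space, outside a closed subset of $\PP(V^*)$,
and verified the duality in five cases.

Two of these cases have a common origin. The Veronese variety
$\PP^5\subset\PP^{20}$ and the $G_2$ Grassmannian in $\PP^{13}$ are
\emph{adjoint varieties}, that is, closed orbits in the projectivization of a
simple Lie algebra $\fg$. In both cases the dual turned out to be a double
covering of $\PP(\fg)$ with a sheaf of algebras. It is natural to ask what
happens for the other Lie algebras. We give a complete answer.

\begin{theo}\label{introadj}
Let $X\subset\PP(\fg)$ be the adjoint variety of a simple Lie algebra of rank at
least~$2$. If $\fg$ has type $A$, $B$, $C$, $F$ or $G$, then $X$ is homologically
projectively dual to a twisted noncommutative crepant resolution $(Y,\CB)$ of an
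explicit finite covering $Y\to\PP(\fg)$. Its degree is the number of long simple
roots plus one. If $\fg$ has type $D_\ell$, $\ell\ge4$, or $E_\ell$, then there
is no Lefschetz decomposition of $\D^b(X)$ whose dual is given by a coherent
sheaf of algebras on $\PP(\fg)$, even over a dense open subset.
\end{theo}

In type $B_\ell$ this is a new infinite series of dual varieties. The isotropic
Grassmannian $\OGr(2,2\ell+1)$ is dual to the $\ell$-fold covering which records
a pair of opposite eigenvalues of a skew-symmetric matrix. In type $F_4$ we get a
triple covering of $\PP^{51}$. In type $G_2$ the theorem extends the duality of
\cite{K1} over the subset which was removed there. Types $A$ and $C$ were
essentially known \cite{K2,K3}.

The positive part of the theorem is proved without guessing the dual or the
kernel of the duality. It follows from a general criterion.

\begin{theo}\label{introcrit}
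Let $X\subset\PP(V)$ be a smooth variety with $\omega_X\cong\CO_X(-i)$,
$2\le i<\dim X$. Assume that vector bundles $E_1,\dots,E_m$ and their twists by
$\CO_X(1),\dots,\CO_X(i-1)$ form a full exceptional collection. Assume also that
there are integers $d_1,\dots,d_m$ such that
$$
\Ext^q(E_a,E_b(k))\ne0\quad\Longrightarrow\quad q+2k+d_b-d_a\ge1
\leqno{(*)}
$$
whenever $k\ge1$, or $k=0$ and $a<b$. Then $X$ is homologically projectively dual
to a twisted noncommutative crepant resolution of a Gorenstein Fano variety $Y$,
finite over $\PP(V^*)$.
\end{theo}

Condition $(*)$ says that the algebra of the collection has a positive grading
in which the linear forms on $\PP(V)$ have degree $2$. In other words, every
hyperplane section of $X$ behaves like a noncommutative quadric, and $\CB$ plays
the role of its Clifford algebra. For an exceptional pair $(*)$ holds
automatically. So for any full collection of the kind considered in \cite{K1} we
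get the compact dual which was expected there.

Let us explain the idea of the proof. The category $\CC$ is always the category
of perfect modules over a sheaf of DG-algebras $\CB$ on $\PP(V^*)$. We compute a
filtration of $\CB$ and see that $(*)$ forces its cohomology to lie in
nonpositive degrees. On the other hand, the Serre functor of $\CC$ is a twist and
a shift \cite{K5}, so $\CB$ is selfdual. We show that these two facts leave room
for only one cohomology sheaf. The negative part of theorem~\ref{introadj} is
topological. If $\CC$ comes from a sheaf of algebras, then the monodromy permutes
the simple modules, and the Lefschetz monodromy group of $X$ has to be a
symmetric group. The same observation identifies $Y$ in the positive cases.

A few words about earlier work. Descriptions of $\CC$ by sheaves of
$A_\infty$-algebras were given for Veronese embeddings in \cite{BDFIK}.
Noncommutative resolutions appear as duals of Pfaffian varieties in \cite{RS}.
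The device of playing a one-sided bound on degrees against Serre duality is
familiar from proofs of Koszulity, see for instance \cite{BM}. The exceptional
collections which we use in types $B$ and $F$ are due to Kuznetsov \cite{K4} and
Smirnov \cite{S}. The cohomology of hyperplane sections of adjoint varieties was
studied in \cite{BP}.

We should also say what is not proved. We do not solve the problem of
geometricity for an arbitrary variety. Our results concern duals which are finite
over $\PP(V^*)$, and the obstruction shows that these are rare. We do not know
whether the condition on the monodromy is sufficient, and we do not compute the
Brauer class of $\CB$.

The paper is organized as follows. In section~1 we state the results precisely.
Section~2 contains the homological background. In section~3 we construct the
algebra $\CB$, and in section~4 we construct $Y$ and prove the criterion.
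Section~5 is devoted to the monodromy, and section~6 to the adjoint varieties.

\section{Statement of results}

We work over $\C$. Assume that we have the following {\bf data}:
\begin{enumerate}
\renewcommand{\labelenumi}{(D.\theenumi)}
\item a smooth connected projective variety $X\subset\PP(V)$, not contained in a
hyperplane;
\item objects $E_1,\dots,E_m$ of $\D^b(X)$.
\end{enumerate}
We denote
\begin{itemize}
\item $n=\dim X$, $N=\dim V$, $\BP=\PP(V^*)$;
\item $X^\vee\subset\BP$ --- the projectively dual variety, and
$\BP^\circ=\BP\setminus X^\vee$;
\item $\alpha:\CX\to X\times\BP$ --- the universal hyperplane section, and
$\pi:\CX\to\BP$ --- the projection;
\item $\CA=\langle E_1,\dots,E_m\rangle\subset\D^b(X)$.
\end{itemize}
We impose the following {\bf conditions}:
\begin{enumerate}
\renewcommand{\labelenumi}{(C.\theenumi)}
\item $\omega_X\cong\CO_X(-i)$ with $2\le i<n$;
\item $(E_1,\dots,E_m,E_1(1),\dots,E_m(1),\dots,E_1(i-1),\dots,E_m(i-1))$ is a
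full exceptional collection;
\item $\Hom(E_a,E_b(k)[p])=0$ for $p\le-2k$, whenever $1\le k\le i$, or $k=0$ and
$a<b$.
\end{enumerate}
The inequality $i<n$ excludes only linear spaces and quadrics. If bundles $E_a$
satisfy $(*)$, then the objects $E_a[-d_a]$ satisfy (C.3).

A {\sf noncommutative variety finite over $\BP$} is a pair $(Y,\CB)$, where
$g:Y\to\BP$ is a finite morphism and $\CB$ is a coherent sheaf of
$\CO_Y$-algebras. It is {\sf homologically projectively dual} to $X$ if
$\Perf(Y,\CB)$ is equivalent over $\BP$ to the category $\CC$ recalled in
subsection~\ref{sshpd}. For a subspace $L\subset V^*$ of dimension $r$ we put
$X_L=X\cap\PP(L^\perp)$ and $Y_L=g^{-1}(\PP(L))$.

\begin{definition}
A subspace $L$ is {\sf admissible} if $\dim X_L=n-r$ and $\dim Y_L=\dim Y+r-N$.
Here a negative dimension means that the scheme is empty.
\end{definition}

\begin{theorem}\label{themain}
If conditions {\rm(C.1)--(C.3)} are satisfied, then $X$ is homologically
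projectively dual to a noncommutative variety $(Y,\CB)$ finite over $\BP$.
Moreover,

\noindent $1)$ $Y$ is an irreducible normal variety with rational Gorenstein
singularities, $\dim Y=n+N-2i$ and $\omega_Y\cong\CO_Y(i-N)$; in particular
$2i>n$;

\noindent $2)$ $\CB$ is a maximal Cohen--Macaulay sheaf with center $\CO_Y$, it
has finite global dimension, and it is Azumaya precisely over the smooth locus of
$Y$;

\noindent $3)$ for any admissible $L$ there are semiorthogonal decompositions
$$
\begin{array}{ll}
\Perf(X_L)=\langle\Perf(Y_L,\CB),\CA(1),\dots,\CA(i-r)\rangle,&\text{if $r\le i$,}
\smallskip\\
\Perf(Y_L,\CB)=\langle\CA'(i-r),\dots,\CA'(-1),\Perf(X_L)\rangle,&\text{if $r\ge i$,}
\end{array}
$$
where $\CA'\cong\CA$.
\end{theorem}

Property $2)$ is what we mean by a twisted noncommutative crepant resolution.
The next theorem does not use conditions (C.1)--(C.3). We write $H_\van$ for the
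vanishing cohomology of a smooth hyperplane section $X_H$, with rational
coefficients.

\begin{theorem}\label{themon}
Let $\CC$ be the dual category of $X$ with respect to any Lefschetz
decomposition. Assume that over a dense open subset $U\subset\BP$ it is
equivalent to $\Perf(U,\CB)$ for a coherent sheaf of algebras $\CB$. Then the
monodromy group of $H_\van$ is the symmetric group $\FS_\delta$, where
$\delta=\dim H_\van+1$. If $\delta>1$, the Picard--Lefschetz transformations are
transpositions.
\end{theorem}

Now let $V=\fg$ be a simple Lie algebra of rank $\ell\ge2$, identified with its
dual by the Killing form, and let $X$ be the adjoint variety. Then (C.1) holds
with $n=2i-1$. Denote by $\Delta$ the invariant polynomial on $\fg$ whose
restriction to a Cartan subalgebra $\ft$ is the product of all long roots.
Consider the following polynomials $\chi_x(s)$ depending on $x\in\fg$.
$$
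\begin{array}{c|c|c|c|c|c}
\fg & X & i & \chi_x(s) & \delta=\deg_s\chi & e\\ \hline
A_\ell & \Fl(1,\ell;\ell+1) & \ell & \det(s-x) & \ell+1 & 1\\
B_\ell,\ \ell\ge3 & \OGr(2,2\ell+1) & 2\ell-2 &
t^{-1}\det(t-x),\ \ s=t^2 & \ell & 2\\
C_\ell & \PP^{2\ell-1} & \ell & s^2-\det x & 2 & \ell\\
F_4 & F_4/P_1 & 8 & s^3+a_8(x)s+a_{12}(x) & 3 & 4\\
G_2 & G_2/P_2 & 3 & s^2-\Delta(x) & 2 & 3
\end{array}
$$
The invariants $a_8$ and $a_{12}$ are defined in lemma~\ref{invariants}. The
polynomial $\chi$ is homogeneous if $s$ is given degree $e$.

\begin{theorem}\label{theadj}
$1)$ In each case of the table $X$ has a collection satisfying {\rm(C.1)--(C.3)},
and $Y$ is the hypersurface $\{\chi_x(s)=0\}$ in the total space of
$\CO_{\PP(\fg)}(e)$.

\noindent $2)$ If $\fg$ has type $D_\ell$, $\ell\ge4$, or $E_\ell$, then the
assumption of theorem~$\ref{themon}$ fails for every Lefschetz decomposition of
$\D^b(X)$.
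\end{theorem}

The proof of theorem~\ref{themain} goes in the following steps.

\begin{description}
\item[Step 1] We construct a generator $\CG$ of $\CC$ over $\BP$ and compute a
filtration of its endomorphism algebra $\CB$, see subsection~\ref{ssgen}.
\item[Step 2] We show that (C.3) is equivalent to the vanishing of the higher
cohomology of all nonnegative twists of $\CB$, see subsection~\ref{sspos}.
\item[Step 3] We bound the dimension of the support of $\CB$ and deduce that
$\CB$ is a Cohen--Macaulay sheaf, see subsection~\ref{sssheaf}.
\item[Step 4] We define $Y$ as the spectrum of the center of $\CB$ and read off
its properties from the Serre functor, see subsection~\ref{sscenter}.
\end{description}

\section{Homological background}

All functors are derived, and $\Hom^p(F,G)=\Hom(F,G[p])$. Categories linear over
a base and their base changes are understood in the sense of \cite{P}.

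\subsection{Multiplicities}

Let $(F_1,\dots,F_s)$ be an exceptional collection. Any object $G$ of the
category it generates has a canonical filtration with factors $G_u\otimes F_u$,
where $G_u\in\D^b(\C)$. The factor with $u=s$ is the subobject and the one with
$u=1$ is the quotient. We call $G_u$ the {\sf multiplicities} of $G$. They are
exact functors of $G$.

\begin{lemma}\label{mult}
Assume that $\Hom^p(F_u,F_v)=0$ for $u<v$, $p\le0$. If $\Hom^p(G,F_v)=0$ for all
$v$ and all $p<0$, then all the multiplicities of $G$ lie in $\D^{\le0}$.
\end{lemma}
\begin{proof}
Let $G\ne0$. Let $t$ be the top degree in which some multiplicity has
cohomology, and let $v$ be the least index with $H^t(G_v)\ne0$. Consider the
triangle $G'\to G\to G''$ with $G'\in\langle F_v,\dots,F_s\rangle$ and
$G''\in\langle F_1,\dots,F_{v-1}\rangle$. Then $\RHom(G',F_v)=G_v^*$. For $u<v$ we
have $G_u\in\D^{\le t-1}$ and $\RHom(F_u,F_v)\in\D^{\ge1}$, hence
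$\RHom(G'',F_v)\in\D^{\ge2-t}$. Therefore $\Hom^{-t}(G,F_v)\cong H^t(G_v)^*\ne0$,
and so $t\le0$.
\end{proof}

\subsection{The dual category}\label{sshpd}

A {\sf Lefschetz decomposition} is a semiorthogonal decomposition
$\D^b(X)=\langle\CA_0,\CA_1(1),\dots,\CA_{j-1}(j-1)\rangle$ with
$\CA_0\supset\dots\supset\CA_{j-1}$. By \cite{K2,P} it induces a $\BP$-linear
semiorthogonal decomposition
\begin{equation}\label{sodx}
\D^b(\CX)=\langle\CC,\alpha^*(\CA_1(1)\boxtimes\D^b(\BP)),\dots,
\alpha^*(\CA_{j-1}(j-1)\boxtimes\D^b(\BP))\rangle,
\end{equation}
where
$$
\CC=\{F\in\D^b(\CX)\ |\ \alpha_*F\in\CA_0\boxtimes\D^b(\BP)\}.
$$
Its base change to a point $H\in\BP$ is
\begin{equation}\label{sodh}
\Perf(X_H)=\langle\CC_H,\CA_1(1),\dots,\CA_{j-1}(j-1)\rangle.
\end{equation}
Under conditions (C.1) and (C.2) we have $j=i<N$ and $\CA_k=\CA$ for all $k$.
We will use two results about this case.

\begin{theorem}[{\cite{K2}, \cite[Theorem 8.7]{P}}]\label{hpd}
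The decompositions of theorem~$\ref{themain}$, part $3)$, hold for every $L$, if
$X_L$ is understood as a derived intersection and $\Perf(Y_L,\CB)$ is replaced
with the base change of $\CC$ to $\PP(L)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.5]{K5}}]\label{serre}
The Serre functor of $\CC$ is $F\mapsto F\otimes\pi^*\CO_\BP(i-N)[D]$, where
$D=n+N-2i$.
\end{theorem}

The cited theorem is applied here to the divisor $\CX\subset X\times\BP$ of
bidegree $(1,1)$ and to the rectangular decomposition of length $i$ with block
$\CA\boxtimes\D^b(\BP)$. It says that the Serre functor is the twist by
$\omega_\CX(i-1,i-1)$ followed by the shift by $\dim\CX+2-2i$.

\subsection{Homologically homogeneous algebras}

The following result is due to Brown and Hajarnavis \cite{BH}, and to Stafford
and Van den Bergh \cite{SV}.

\begin{theorem}\label{homhom}
Let $\Lambda$ be an algebra which is a finite module over a finitely generated
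central $\C$-subalgebra. Assume that all simple $\Lambda$-modules have the same
finite projective dimension $D$. Then $\Lambda$ is a finite product of prime
rings of global dimension $D$. Its center is normal, has pure dimension $D$ and
rational singularities, and $\Lambda$ is a maximal Cohen--Macaulay module over it.
\end{theorem}

\section{The universal hyperplane section}

In this section we assume (C.1) and (C.2). Condition (C.3) will be mentioned
explicitly.

\subsection{Notation}

For all integers $k$ put
$$
E_{a,k}=E_a(k)[-2k].
$$
We order these objects lexicographically by $(k,a)$. Then (C.3) is equivalent to
\begin{equation}\label{c3}
\Hom^{\le0}(E_{a,k},E_{b,l})=0\qquad\text{for $(k,a)<(l,b)$ and $l-k\le i$.}
\end{equation}
The objects $E_{a,k}$ with $0\le k\le i-1$ form a full exceptional collection.
For $F\in\D^b(X)$ we denote by $F_{a,k}$ the corresponding multiplicities.
Similarly, any $F\in\D^b(X\times\BP)$ has a filtration with factors
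$E_{a,k}\boxtimes F_{a,k}$, where $F_{a,k}\in\D^b(\BP)$. In both cases we put
$F_{[k]}=\bigoplus_aF_{a,k}$.

Let $\Pi_1,\dots,\Pi_m\in\CA$ be the exceptional collection dual to $(E_a)$, so
that $\RHom(\Pi_a,E_b)$ is $\C$ for $a=b$ and zero otherwise. Put
$\Pi=\bigoplus\Pi_a$ and
$$
W_0=\Pi_{[0]}=\RHom(\Pi,\Pi),\qquad
W_{k+1}=(\Pi(-1)[1])_{[k]}\quad\text{for $0\le k\le i-1$.}
$$

\subsection{The generator}\label{ssgen}

Decompose $\alpha^*(\Pi\boxtimes\CO_\BP)$ with respect to (\ref{sodx}):
\begin{equation}\label{tri}
K\to\alpha^*(\Pi\boxtimes\CO_\BP)\to\CG,\qquad K\in{}^\perp\CC,\quad\CG\in\CC.
\end{equation}
Let $\CB=\pi_*\RCHom(\CG,\CG)$. This is a sheaf of DG-algebras on $\BP$ with
bounded coherent cohomology. Since (\ref{sodx}) is $\BP$-linear, for any
$F\in\CC$ we have
\begin{equation}\label{phi}
\Phi(F):=\pi_*\RCHom(\CG,F)\cong\pi_*\RCHom(\alpha^*(\Pi\boxtimes\CO_\BP),F)
\cong(\alpha_*F)_{[0]}.
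\end{equation}

\begin{lemma}\label{morita}
The functor $\Phi$ gives a $\BP$-linear equivalence $\CC\cong\Perf(\BP,\CB)$.
Every $\CB$-module with bounded coherent cohomology is perfect.
\end{lemma}
\begin{proof}
Let $\CC_{qc}\subset\D_{qc}(\CX)$ be the closure of $\CC$ under colimits. For
$F\in\CC_{qc}$ the object $\alpha_*F$ still has a finite filtration with factors
$E_a\boxtimes(\alpha_*F)_{a,0}$, and (\ref{phi}) still holds. Since $\alpha$ is a
closed embedding, $\Phi(F)=0$ implies $F=0$. The functor $\Phi$ is $\BP$-linear,
commutes with colimits, and has the left adjoint $M\mapsto\pi^*M\otimes\CG$. By
the Barr--Beck theorem it identifies $\CC_{qc}$ with the derived category of
quasicoherent $\CB$-modules. Passing to compact objects we get the first claim.
If $\Phi(F)$ has bounded coherent cohomology, then so do $\alpha_*F$ and $F$.
Since $\CX$ is smooth, $F$ is perfect, and the second claim follows.
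\end{proof}

\begin{proposition}\label{filt}
The complex $\CB$ has a filtration in $\D^b(\BP)$ whose factors, from the
subobject to the quotient, are
$$
W_0\otimes\CO_\BP,\quad W_1\otimes\CO_\BP(-1),\quad\dots,\quad
W_i\otimes\CO_\BP(-i).
$$
\end{proposition}
\begin{proof}
For any $y\in\D^b(X\times\BP)$ we have an exact triangle
\begin{equation}\label{div}
y\to\alpha_*\alpha^*y\to y(-1,-1)[1].
\end{equation}
The object $K$ has a filtration whose factors, from the subobject to the
quotient, are $\alpha^*y_{i-1},\dots,\alpha^*y_1$ with
$y_k\in\CA(k)\boxtimes\D^b(\BP)$. Put $M_k=(y_k)_{[k]}$ and $M_0=M_i=0$. Since
$E_{a,k}(-1)=E_{a,k-1}[-2]$, triangle (\ref{div}) gives
$$
(\alpha_*\alpha^*y_k)_{[k]}=M_k,\qquad
(\alpha_*\alpha^*y_k)_{[k-1]}=M_k(-1)[-1],
$$
and the other multiplicities of $\alpha_*\alpha^*y_k$ vanish. Hence for
$0\le k\le i-1$ we have exact triangles
\begin{equation}\label{mk}
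(\alpha_*K)_{[k]}\to M_k\to M_{k+1}(-1).
\end{equation}

For $k\ge1$ we have $(\alpha_*\CG)_{[k]}=0$ by the definition of $\CC$. So
(\ref{tri}) and (\ref{div}) give $(\alpha_*K)_{[k]}\cong W_{k+1}\otimes\CO(-1)$.
By descending induction $M_k$ has a filtration with factors
$W_{k+1}\otimes\CO(-1),\dots,W_i\otimes\CO(k-i)$.

For $k=0$ triangle (\ref{mk}) gives $(\alpha_*K)_{[0]}\cong M_1(-1)[-1]$. Hence
from (\ref{tri}) and (\ref{phi}) we get an exact triangle
$$
(\alpha_*\alpha^*(\Pi\boxtimes\CO_\BP))_{[0]}\to\CB\to M_1(-1).
$$
By (\ref{div}) its first term has a filtration with factors $W_0\otimes\CO$ and
$W_1\otimes\CO(-1)$.
\end{proof}

\subsection{Positivity}\label{sspos}

For the proof of the main theorem we need only the implication
$(i)\Rightarrow(ii)$ below. The others show that (C.3) is exactly the condition
under which this generator has no higher cohomology.

\begin{proposition}\label{pos}
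The following are equivalent:

$(i)$ condition {\rm(C.3)} holds;

$(ii)$ $W_l\in\D^{\le0}$ for all $0\le l\le i$;

$(iii)$ $H^p(\BP,\CB(k))=0$ for all $p>0$, $k\ge0$.

\noindent If they hold, then $\CB\in\D^{\le0}(\BP)$ and $\CB\ne0$.
\end{proposition}
\begin{proof}
$(i)\Rightarrow(ii)$: Lemma~\ref{mult} applied to $\Pi\in\CA$ gives
$W_0\in\D^{\le0}$. So $\Pi$ is an iterated extension of objects $E_a[j]$,
$j\ge0$. By (\ref{c3}) the same lemma applies to $E_a(-1)[1]=E_{a,-1}[-1]$ and
the full collection $(E_{b,k})$. Thus the multiplicities of $E_a(-1)[1]$ lie in
$\D^{\le0}$, and hence so do those of $\Pi(-1)[1]$.

$(ii)\Rightarrow(i)$: The category $\CA$ is the category of perfect modules over
the nonpositively graded DG-algebra $W_0$. The objects $E_a$ correspond to
distinct one-dimensional modules in degree zero. This gives (\ref{c3}) for $k=l$.
It also shows that $E_a$ is a direct summand of an iterated extension of objects
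$\Pi[j]$, $j\ge0$. Therefore $E_{a,-1}=E_a(-1)[2]$ is an iterated extension of
objects $E_{b',l'}[j]$ with $j\ge1$ and $0\le l'\le i-1$. Now use induction in
$l-k$. We may assume that $k=-1$ and $0\le l\le i-1$. We have
$\Hom^{<0}(E_{b',l'},E_{b,l})=0$ by (C.2) and the induction hypothesis, hence
$\Hom^{\le0}(E_{a,-1},E_{b,l})=0$.

$(ii)\Leftrightarrow(iii)$: Let $k\ge0$. Since $i<N$, the bundles $\CO(k-l)$ with
$k<l\le i$ are acyclic. So by proposition~\ref{filt} the complex $\RG(\CB(k))$ has
a filtration with factors $W_l\otimes S^{k-l}V$, $l\le\min(k,i)$. One implication
is clear, and the other follows by induction in $k$, because $W_k$ is the last
factor.

The final claim follows from proposition~\ref{filt} and from
$\RG(\CB)=W_0\ne0$.
\end{proof}

\section{Construction of $Y$}

In this section we assume (C.1)--(C.3). Recall that $D=n+N-2i$, and put
$$
c=\dim\BP-D=2i-n-1.
$$
We identify $\CC$ with $\Perf(\BP,\CB)$. All twists are by $\CO_\BP(1)$.

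\subsection{Concentration in one degree}\label{sssheaf}

Since $\CB\in\D^{\le0}$, the category of $\CB$-modules has the standard
t-structure, and $M=\CH^0(\CB)$ is a $\CB$-module in its heart. All the sheaves
$\CH^j(\CB)$ are modules over $\CH^0(\CB)$, so $M$ and $\CB$ have the same
support. Denote its dimension by $s$.

\begin{lemma}\label{supp}
We have $s\le D$.
\end{lemma}
\begin{proof}
By lemma~\ref{morita} the module $M$ is perfect, so $\CE=\RCHom_\CB(M,M)$ lies in
$\D^b(\BP)$. Moreover, $\CE\in\D^{\ge0}$. The sheaf $\CH^0(\CE)$ contains the
identity of $M$, so its support has dimension $s$. Hence for $k\gg0$ the
dimension of $\Hom_\CB(M,M(k))$ is a polynomial in $k$ of degree $s$. By
theorem~\ref{serre} it equals
$$
h^D(\BP,\CE(i-N-k))\le\sum_{j\le D}h^j(\BP,\CH^{D-j}(\CE)(i-N-k)).
$$
For a coherent sheaf $\CF$ on $\BP$ and $k\gg0$ the space $H^j(\CF(-k))$ is dual
to $H^0(\CExt^{N-1-j}(\CF,\omega_\BP)(k))$, and the support of this $\CExt$ sheaf
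has dimension at most $j$. So the right hand side is $O(k^D)$.
\end{proof}

\begin{proposition}\label{cm}
We have $c\ge0$, and $\CB$ is a Cohen--Macaulay sheaf of pure codimension $c$ on
$\BP$, placed in degree zero.
\end{proposition}
\begin{proof}
Let $\CB^*=\RCHom(\CB,\CO_\BP)$. Theorem~\ref{serre} and the Serre duality on
$\BP$ give
$$
H^j(\CB(k))\cong H^{D-j}(\CB(i-N-k))^*\cong H^{j+c}(\CB^*(k-i)).
$$
Taking $k\gg0$ we see that
\begin{equation}\label{iff}
\CH^j(\CB)\ne0\quad\Longleftrightarrow\quad\CH^{j+c}(\CB^*)\ne0.
\end{equation}
Let $c'\ge0$ be the codimension of the support of $\CB$. Then $c'\ge c$ by
lemma~\ref{supp}. We have $\CExt^q(\CH^j(\CB),\CO_\BP)=0$ for $q<c'$ and for
$j>0$, hence $\CB^*\in\D^{\ge c'}$. By (\ref{iff}) we get $\CH^j(\CB)=0$ for
$j<c'-c$. Since $\CB$ is a nonzero object of $\D^{\le0}$, it follows that $c'=c$
and that $\CB$ is a sheaf. Using (\ref{iff}) again we see that $\CB^*$ is
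concentrated in degree $c$. This means that $\CB$ is Cohen--Macaulay of pure
codimension $c$.
\end{proof}

Thus $\CB$ is a coherent sheaf of ordinary $\CO_\BP$-algebras.

\subsection{The center}\label{sscenter}

We define $g:Y\to\BP$ as the relative spectrum of the center of $\CB$, and
consider $\CB$ as a sheaf on $Y$.

\begin{lemma}\label{normal}
The scheme $Y$ is an irreducible normal variety of dimension $D$ with rational
singularities. The sheaf $\CB$ is a maximal Cohen--Macaulay order of finite
global dimension in a central simple algebra over $\C(Y)$.
\end{lemma}
\begin{proof}
Let $S$ and $S'$ be simple $\CB$-modules. They are supported at closed points, so
they are not changed by twists. By theorem~\ref{serre} we have
$\Ext^j(S,S')\cong\Ext^{D-j}(S',S)^*$. This space is zero for $j>D$, and is
nonzero for $j=D$, $S'=S$. So every simple module has projective dimension $D$,
and theorem~\ref{homhom} applies over each affine open subset of $\BP$.

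It remains to check that $Y$ is connected. Let $L$ be a general subspace of
dimension $i$. Then $X_L$ is smooth and connected, because $n>i$. Since
$D\ge N-i$, the image of every component of $Y$ meets $\PP(L)$. If $Y$ were
disconnected, the base change of $\CC$ to $\PP(L)$ would be an orthogonal sum of
two nonzero categories. But by theorem~\ref{hpd} it is equivalent to $\D^b(X_L)$,
which has no such decomposition.
\end{proof}

Let $\omega_\CB=\CHom_{\CO_Y}(\CB,\omega_Y)$ be the dualizing bimodule.

\begin{lemma}\label{bimod}
There is an isomorphism of $\CB$-bimodules $\omega_\CB\cong\CB(i-N)$.
\end{lemma}
\begin{proof}
By the duality theorem $F\mapsto F\otimes_\CB\omega_\CB[D]$ is a Serre functor of
$\Perf(Y,\CB)$. So theorem~\ref{serre} and the uniqueness of the Serre functor
give a functorial isomorphism $\theta_F:F\otimes_\CB\omega_\CB\to F(i-N)$. In
particular, $\theta_\CB$ is an isomorphism of right modules. Any
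$b\in H^0(\CB(k))$ defines by left multiplication a morphism $\CB(-k)\to\CB$, so
$$
\theta_\CB\circ b=b\circ\theta_{\CB(-k)}.
$$
Let $k\ge0$. Taking for $b$ the sections of $\CO_\BP(k)$, which have no common
zero, we see that $\theta_{\CB(-k)}$ is the twist of $\theta_\CB$. Hence
$\theta_\CB$ commutes with left multiplication by every $b$. For $k\gg0$ these
sections generate $\CB(k)$.
\end{proof}

\begin{corollary}\label{azum}
We have $\omega_Y\cong\CO_Y(i-N)$, and $\CB$ is Azumaya precisely over the smooth
locus of $Y$.
\end{corollary}
\begin{proof}
Since $Y$ is normal, we have the reduced trace $\trd:\CB\to\CO_Y$, and $\trd(1)$
is invertible. A local section $\varphi$ of $\omega_\CB$ commutes with $\CB$ if
and only if it kills all commutators. Looking at the generic point we see that in
this case $\varphi=t\cdot\trd$, where $t=\varphi(1)/\trd(1)$ is a section of
$\omega_Y$. Thus the center of the bimodule $\omega_\CB$ is $\omega_Y\cdot\trd$.
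By lemma~\ref{bimod} it is isomorphic to $\CO_Y(i-N)$ and freely generates
$\omega_\CB$. So the form $\trd(bb')$ identifies $\CB$ with $\CHom(\CB,\CO_Y)$.

Over the smooth locus the Cohen--Macaulay sheaf $\CB$ is locally free. Its fibers
have nondegenerate trace forms, hence are semisimple. So there $\CB$ is separable
over its center, that is, Azumaya. Conversely, the center of an Azumaya algebra of
finite global dimension is regular.
\end{proof}

\subsection{Proof of theorem~\ref{themain}}

The duality follows from lemma~\ref{morita} and proposition~\ref{cm}. Parts $1)$
and $2)$ follow from lemma~\ref{normal} and corollary~\ref{azum}. If $L$ is
admissible, then the equations of $\PP(L^\perp)$ form a regular sequence on $X$,
and those of $\PP(L)$ form a regular sequence on the Cohen--Macaulay sheaf $\CB$.
So the derived base changes coincide with the usual ones, and $3)$ follows from
theorem~\ref{hpd}. \qed

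\medskip

We will need one more property of $Y$. Recall that an admissible subcategory of
the derived category of a smooth projective variety is smooth \cite{LS}, and that
a finite dimensional algebra which is smooth as a DG-algebra has finite global
dimension.

\begin{lemma}\label{etale}
If $n=2i-1$, then over $\BP^\circ$ the morphism $g$ is \'etale and $\CB$ is
Azumaya.
\end{lemma}
\begin{proof}
Here $c=0$, so $\CB$ is locally free over $\CO_\BP$. Its fibers $\CB_H$ are
selfinjective by lemma~\ref{bimod}. If $H\in\BP^\circ$, then
$\Perf(\CB_H)=\CC_H$ is admissible in $\D^b(X_H)$, so $\CB_H$ has finite global
dimension and therefore is semisimple. Thus $\CB$ is a separable algebra over
$\BP^\circ$. A separable algebra is Azumaya over its center, and the center is
\'etale.
\end{proof}

\section{Monodromy}

In this section we make only the assumptions of theorem~\ref{themon}.
We use the following standard facts \cite{V}. The group $\pi_1(\BP^\circ)$ is
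generated by the meridians of $X^\vee$, and these are all conjugate. A meridian
$\gamma$ acts on $H^\bullet(X_H,\QQ)$ by a Picard--Lefschetz transformation, so
$\gamma-1$ has rank at most one. Finally, $H^\bullet(X_H,\QQ)$ is the direct sum of
$H_\van$ and of the space of invariants, which is the image of $H^\bullet(X,\QQ)$.

Shrinking $U$ we may assume that $U\subset\BP^\circ$, and that $\CB$ is locally
free and has a nilpotent ideal $J$ such that $\CB/J$ is locally free and
separable. Let $\Sigma\to U$ be the spectrum of the center of $\CB/J$. This is a
finite \'etale covering, and its fiber $\Sigma_H$ is the set of simple
$\CB_H$-modules.

\begin{lemma}\label{perm}
There is a $\pi_1(U)$-equivariant embedding
$\QQ[\Sigma_H]\to H^\bullet(X_H,\QQ)$ whose composition with the projection to
$H_\van$ is surjective. The action of $\pi_1(U)$ on $\Sigma_H$ factors through
$\pi_1(\BP^\circ)$, and a meridian acts either trivially or by a transposition.
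\end{lemma}
\begin{proof}
Send $\sigma\in\Sigma_H$ to the Chern character of the corresponding
indecomposable projective module $P_\sigma\in\CC_H\subset\D^b(X_H)$. \'Etale
locally on $U$ the algebra $\CB/J$ is a product of matrix algebras, and its
idempotents lift to $\CB$. So the $P_\sigma$ extend to perfect complexes on the
family of hyperplane sections, and our map is equivariant.

The algebra $\CB_H$ has finite global dimension, as was recalled before
lemma~\ref{etale}. By \cite[Proposition 2.5]{Ke} the classes of the $P_\sigma$ form
a basis of its Hochschild homology. Hochschild homology is additive with respect
to (\ref{sodh}), see \cite{K6}. Under the Hochschild--Kostant--Rosenberg
isomorphism the summands corresponding to $\CA_k(k)$ consist of classes restricted
from $X$. This proves the first claim. The second follows, because a permutation
matrix $\gamma\ne1$ with $\gamma-1$ of rank one is a transposition.
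\end{proof}

\noindent{\bf Proof of theorem~\ref{themon}.}
If $\pi_1(\BP^\circ)$ acts trivially on $\Sigma_H$, then $H_\van=0$. Otherwise it
acts through a group generated by conjugate transpositions. Such a group has just
one nontrivial orbit, of some cardinality $\delta$, and is the full symmetric group
of this orbit. So $\QQ[\Sigma_H]$ is the sum of the standard
$(\delta-1)$-dimensional representation of $\FS_\delta$ and of a trivial one. It
surjects onto $H_\van$, which has no invariants, and the kernel consists of
invariants. Hence $H_\van$ is the standard representation. \qed

\section{Adjoint varieties}

In this section we prove theorem~\ref{theadj}. First we check condition $(*)$
case by case. Then we identify $Y$, and finally we treat types $D$ and $E$.

\subsection{Types $C$, $G$ and $F$}

\begin{lemma}\label{twoblocks}
Let $E_1,\dots,E_m$ be vector bundles. Assume that for some $t$ we have
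$\Hom(E_a,E_b)=0$ whenever $a<b\le t$ or $t<a<b$. Then $(*)$ holds.
\end{lemma}
\begin{proof}
Take $d_a=0$ for $a\le t$ and $d_a=1$ for $a>t$.
\end{proof}

In particular, $(*)$ holds for any pair. In type $C_\ell$ we take the pair
$(\CO,\CO_{\PP^{2\ell-1}}(1))$. In type $G_2$ we take $(\CO,\CU^*)$, where $\CU$
is the tautological bundle of rank $2$, see \cite[6.4]{K1}.

In type $F_4$ condition (C.2) holds by \cite{S} for the triple $(\CO,\CU,\CT)$.
Here $\CU$ is the irreducible homogeneous bundle of rank $6$ with highest weight
$\omega_4$, and $\CT$ is the nontrivial extension $0\to\CO\to\CT\to T_X\to0$. Both
bundles have a nondegenerate form with values in $\CO(1)$. For $\CU$ it comes from
the symplectic form on the standard representation of the Levi factor
$\mathsf{Sp}_6$. The pullback of $\CT$ to the minimal nilpotent orbit is its tangent
bundle, and the form on $\CT$ is the Kirillov--Kostant form, which has weight one.
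Therefore
$$
\Hom(\CU,\CT)\cong\Hom(\CT^*(1),\CU^*(1))\cong\Hom(\CT,\CU)=0,
$$
and lemma~\ref{twoblocks} applies with $t=1$.

\subsection{Type $A$}

Here $X\subset\PP^\ell\times\PP^\ell$ is a $\PP^{\ell-1}$-bundle over either factor
and $\CO_X(1)=\CO(1,1)$. So the bundles $\CO(a,0)$, $0\le a\le\ell$, satisfy (C.2).
We give $\CO(a,0)$ the degree $a$. For $k=0$ condition $(*)$ is clear. For $k\ge1$
we have
$$
\Ext^q(\CO(a,0),\CO(b+k,k))=H^q(X,\CO(u,k)),\qquad u=b-a+k>-\ell.
$$
If $u<0$, then $\CO(u,k)$ is acyclic on the fibers of the second projection. If
$u\ge0$, then $2k+b-a=u+k\ge1$.

\subsection{Type $B$}

Let $\CU$ be the tautological bundle on $X=\OGr(2,2\ell+1)$, and let $\CS$ be the
spinor bundle with highest weight $(\frac12,\dots,\frac12)$. By
\cite[Theorem 7.1]{K4} condition (C.2) holds for the collection
$$
(\CO,\CU^*,S^2\CU^*,\dots,S^{\ell-2}\CU^*,\CS).
$$
We give $S^a\CU^*$ the degree $a$, and $\CS$ the degree $1$.

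\begin{lemma}\label{bott}
If $j\ge0$ and $2-\ell\le t\le-1$, then $S^j\CU^*(t)$ and $S^j\CU^*\otimes\CS(t)$
are acyclic.
\end{lemma}
\begin{proof}
These bundles are irreducible. Adding the half-sum of the positive roots to their
highest weights we get
$$
\textstyle
(j+t+\ell-\frac12,\ t+\ell-\frac32,\ \ell-\frac52,\dots,\frac12)
\quad\text{and}\quad
(j+t+\ell,\ t+\ell-1,\ \ell-2,\dots,1).
$$
In both cases the second coordinate equals one of the subsequent ones, so the
Borel--Bott--Weil theorem applies.
\end{proof}

Now we check $(*)$. Let $0\le a,b\le\ell-2$ and $k\ge0$. We have
$$
S^a\CU\otimes S^b\CU^*(k)\cong\bigoplus_{l=0}^{\min(a,b)}S^{a+b-2l}\CU^*(k-a+l).
$$
By the lemma this bundle is acyclic unless $k+b-a\ge0$. In the latter case
$2k+b-a\ge1$, since $k\ge1$ or $b>a$. Similarly,
$S^a\CU\otimes\CS(k)\cong S^a\CU^*\otimes\CS(k-a)$ is acyclic unless $k\ge a$, and
then $2k+1-a\ge1$. Finally, for morphisms from $\CS$ we only have to consider
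$k\ge1$, and the inequality holds because all the degrees are nonnegative.

\begin{remark}
The same computation shows that the bundles $S^a\CU^*$, $0\le a\le\ell-1$, on
$\Gr(2,2\ell+1)$ satisfy $(*)$. In this case $c=3$, in agreement with the Pfaffian
duality of \cite{RS}.
\end{remark}

\subsection{The spectral covering}

Let $W$ be the Weyl group and $\fc=\ft/W$. The dual variety of $X$ is the
hypersurface $\{\Delta=0\}$, see \cite{T}. Denote by $\fg^\circ$ and $\fc^\circ$
the complements of the zero loci of $\Delta$ in $\fg$ and $\fc$. The next lemma
holds in all types.

\begin{lemma}\label{pione}
$(i)$ The adjoint quotient induces an isomorphism
$\pi_1(\fg^\circ)\cong\pi_1(\fc^\circ)$, which identifies meridians with
meridians.

\noindent $(ii)$ A smooth hyperplane section of $X$ has the same topological Euler
characteristic as $X$.
\end{lemma}
\begin{proof}
$(i)$ By \cite{Ko} the map $\fg\to\fc$ has a section and its fibers are reduced and
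irreducible. The general fiber is the quotient of the group by a maximal torus,
hence is simply connected. So the homotopy exact sequence \cite[Lemma 1.5]{N} gives
the isomorphism. The section takes a small disc on which $\Delta$ has a simple zero
to a disc with the same property, so it takes a meridian to a meridian.

$(ii)$ Take the hyperplane orthogonal to a regular element of $\ft$. It is invariant
under the maximal torus and contains all its fixed points on $X$, which are the
lines spanned by long root vectors.
\end{proof}

\begin{lemma}\label{invariants}
In each case of the table the discriminant of $\chi_x(s)$ is proportional to
$\Delta$, and the nonconstant coefficients of $\chi_x(s)$ form a part of a system of
coordinates on the affine space $\fc$.
\end{lemma}
\begin{proof}
In types $A$, $B$ and $C$ this is clear from the standard description of the roots
and of the invariants. In type $G_2$ the sextic $\Delta$ is not proportional to the
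cube of the quadratic invariant, so it is a generator.

In type $F_4$ choose coordinates on $\ft$ such that the short roots are
$\pm x_a\pm x_b$, and the long roots are $\pm2x_a$ and
$\pm x_1\pm x_2\pm x_3\pm x_4$. The long roots split into three orthogonal frames.
The products over these frames are
$$
q_1=16x_1x_2x_3x_4,\qquad
q_{2},q_3=\sum x_a^4-2\sum_{a<b}x_a^2x_b^2\pm8x_1x_2x_3x_4.
$$
Since $q_2-q_3=q_1$, there are quartics $s_1,s_2,s_3$ with zero sum such that
$s_1-s_2=q_1$, $s_1-s_3=q_2$ and $s_2-s_3=q_3$. They are invariant under the
subgroup $W(D_4)$ generated by the short reflections, and $W/W(D_4)\cong\FS_3$
permutes them. We define $a_8$ and $a_{12}$ by
$$
(s-s_1)(s-s_2)(s-s_3)=s^3+a_8s+a_{12}.
$$
The discriminant of this cubic is $(q_1q_2q_3)^2=\Delta$. The degrees of $W(D_4)$
are $2,4,4,6$ and those of $W$ are $2,6,8,12$. So the ring of $W(D_4)$-invariants is
freely generated by $s_1$, $s_2$ and two $W$-invariants $a_2$, $a_6$. Hence
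$\C[\fc]=\C[a_2,a_6,a_8,a_{12}]$.
\end{proof}

\begin{lemma}\label{tree}
Let $\Gamma$ be a simply laced Dynkin diagram with $\delta-1$ vertices. Assume that
its Artin group acts transitively on $\delta$ points and that the standard
generators act by transpositions. Then $\Gamma$ has type $A_{\delta-1}$, and the
action is the standard one.
\end{lemma}
\begin{proof}
Consider the transpositions as edges of a graph on $\delta$ vertices. The graph is
connected, so it is a tree and the $\delta-1$ transpositions are distinct. Two
distinct transpositions commute if the edges are disjoint, and satisfy the braid
relation otherwise, and never both. Hence $\Gamma$ is the incidence graph of the
edges of the tree. An edge cannot meet three pairwise disjoint edges, so $\Gamma$ has
no trivalent vertex. Since $\Gamma$ has no triangles either, the tree is a path.
\end{proof}

\noindent{\bf Proof of theorem~\ref{theadj}, part 1).}
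We have checked (C.1)--(C.3), and in every case $m$ equals the number $\delta$ of the
table. Let $(Y,\CB)$ be the dual. By lemma~\ref{etale}, for $H\in\BP^\circ$ the
category $\CC_H$ is generated by $\deg g$ orthogonal exceptional objects. So by
(\ref{sodh}) the Euler characteristic of $X_H$ is $\deg g+(i-1)m$. That of $X$ is
$im$. By lemma~\ref{pione} we get $\deg g=\delta$.

By lemma~\ref{invariants} the variety $\fc^\circ$ is the product of an affine space
and of the space of monic polynomials of degree $\delta$ with distinct roots
(possibly with the sum of the roots equal to zero). Hence $\pi_1(\fg^\circ)$ is the
braid group on $\delta$ strands, and its standard generators are meridians. It
surjects onto $\pi_1(\BP^\circ)$, and acts transitively on $g^{-1}(H)=\Sigma_H$
because $Y$ is irreducible. By lemma~\ref{perm} the generators act by
transpositions, so by lemma~\ref{tree} the action is the standard one.

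Thus over $\BP^\circ$ the covering $Y$ is isomorphic to $Y'=\{\chi_x(s)=0\}$. The
hypersurface $\{\chi=0\}\subset\fc\times\C$ is smooth by lemma~\ref{invariants}, and
the map $\fg\to\fc$ is smooth outside a subset of codimension $3$, see \cite{Ko}. So
the hypersurface $Y'$ is smooth in codimension $2$, hence normal. Both $Y$ and $Y'$
are normal and finite over $\BP$, therefore $Y\cong Y'$. \qed

\subsection{Types $D$ and $E$}

\noindent{\bf Proof of theorem~\ref{theadj}, part 2).}
The Schubert cells of $X$ are indexed by the roots, and those of codimension
$(n-1)/2$ correspond to the simple roots, see \cite{J}. Hence
$b_{n+1}(X)=b_{n-1}(X)=\ell$. Since $n-1$ is even, the Lefschetz theorem shows that the
Euler characteristic of $X_H$ exceeds that of $X$ by $\dim H_\van-b_{n+1}(X)$. So
$\dim H_\van=\ell$ by lemma~\ref{pione}.

On the other hand, by lemma~\ref{pione} and \cite{Br} the group $\pi_1(\fg^\circ)$ is
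the Artin group of the Dynkin diagram of $\fg$, and its standard generators are
meridians. If the assumption of theorem~\ref{themon} were satisfied, this group would
surject onto $\FS_{\ell+1}$, with the generators going to transpositions. This
contradicts lemma~\ref{tree}. \qed

\subsection{Linear sections}

We conclude with some consequences. Let $X$ be one of the varieties of the table and
let $L\subset\fg$ be a general subspace of dimension $r$. Then $L$ is admissible and
$X_L$ is smooth. The singular locus of $Y$ has codimension at least $3$. So for
$r\le3$ the variety $Y_L$ is smooth and $\CB$ is Azumaya on it. The Brauer group of a
curve is trivial, and we obtain the following.

\begin{corollary}
For $r=2$ we have
$$
\D^b(X_L)=\langle\D^b(C),\CA(1),\dots,\CA(i-2)\rangle,
$$
where $C\to\PP^1$ is the spectral curve of the pencil $L$. Its genus is
$1+\delta(i-2)/2$, which is $(\ell-1)^2$ in type $B_\ell$ and $10$ in type $F_4$.
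\end{corollary}

In type $G_2$ this is the decomposition of the derived category of the Fano threefold
$V_{18}$ with a curve of genus $2$, found in \cite{K1}. For $r=i$ we get equivalences.

\begin{corollary}
For $r=i$ the variety $X_L$ is a Calabi--Yau variety of dimension $i-1$, and
$\D^b(X_L)\cong\Perf(Y_L,\CB)$, where $Y_L$ is a hypersurface of degree $e\delta$ in
the weighted projective space $\PP(1^i,e)$.
\end{corollary}

For instance, a general threefold linear section of $\OGr(2,7)$ is derived equivalent
to a sextic in $\PP(1,1,1,1,2)$ with a sheaf of algebras. A general sevenfold linear
section of $F_4/P_1$ corresponds in the same way to a hypersurface of degree $12$ in
$\PP(1^8,4)$.

\end{document}
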